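\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal moving domains in heat conduction]{Optimal moving domains in heat conduction: a forward--backward free boundary system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We look for the moving region of prescribed space-time volume that retains the most heat. An optimal region exists in every dimension, and its free boundary is $C^\infty$ outside a closed set of lower dimension. This set can be nonempty already in one space dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper treats the time-dependent form of a classical design problem in heat conduction. Heat is released in $\R^n$ at time $0$. It diffuses inside a region $\Omega_t$, which we may change freely as time passes, and it is lost on reaching the boundary. The total volume $\int_0^T|\Omega_t|\,dt$ is prescribed. We want to choose the regions so that as much heat as possible, counted with a given weight, is left at time $T$. The questions are whether an optimal choice exists and whether its boundary is smooth.

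For stationary problems these questions were answered by Alt and Caffarelli \cite{AC}, by Aguilera, Alt and Caffarelli \cite{AAC}, and by Aguilera, Caffarelli and Spruck \cite{ACS}. In the last paper the free boundary condition prescribes the product of the normal derivatives of the state and of an adjoint state. The elliptic theory of such systems was developed further in \cite{MTV,BMMTV}; see the survey \cite{TV}. For moving domains there are shape derivatives and numerical methods, which assume that the domain is smooth \cite{MZ,BHT}. A symmetric one-dimensional case of our problem is that of the confidence band of least area for Brownian motion, studied in \cite{KMR}. For general data we know of no earlier existence theorem without restrictions on the competing domains, and of no regularity theorem. We prove both, in all dimensions.

The new difficulty is that the state $u$ evolves forward in time and the adjoint state $v$ evolves backward. In the stationary problem the two states are comparable and Lipschitz, and the boundary Harnack principle reduces the system to one equation. Here they solve different equations, so the theory of the scalar parabolic Bernoulli problem \cite{AW} does not apply. The optimality system does not even force them to be continuous. For example, on $\R^2\setminus\{x^2\le 2t\}$ take
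\[
v=x^2-2t,\qquad u=1-\frac{\operatorname{erfc}\big(|x|/(2\sqrt t)\big)}{\operatorname{erfc}(1/\sqrt2)}\ \ (t>0),\qquad u=1\ \ (t\le 0).
\]
This pair solves \eqref{system} below, for a suitable $\Lambda$, away from the origin, and $u$ is discontinuous at the origin. We therefore estimate only the product of the sizes of $u$ and $v$.

We now state the problem precisely. Let $n\ge1$, $T>0$, $m>0$ and $S=\R^n\times(0,T)$. Let $u_0$ be a finite nonzero positive measure on $\R^n$, and let $g\ge0$ be a bounded Borel function which is not a.e.\ zero. Let $X$ be Brownian motion with generator $\Delta$ and initial distribution $u_0$. For an open set $\Omega\subset S$ put
\[
J(\Omega)=\mathbb E\big[g(X_T);\ (X_t,t)\in\Omega\text{ for all }t\in(0,T)\big].
\]
Thus $J(\Omega)=\int g\,u(\cdot,T)\,dx$, where $u$ solves the heat equation in $\Omega$ with initial datum $u_0$ and zero boundary values. The problem is to
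\begin{equation}\label{problem}
\text{maximize }J(\Omega)\text{ among all open sets }\Omega\subset S\text{ with }|\Omega|=m .
\end{equation}
The adjoint state $v$ solves the backward heat equation in $\Omega$ with final datum $g$ and zero boundary values.

Call $\Omega$ \emph{saturated} if it contains every point of $S$ which has a neighborhood $U$ with $|U\setminus\Omega|=0$. Adding these points to an open set does not change its volume and does not decrease $J$. Dimensions are measured in the parabolic metric, in which a smooth moving hypersurface has dimension $n+1$. We prove the following.

\begin{enumerate}
\item Problem \eqref{problem} has a solution (Theorem \ref{thm:original}).
\item For every saturated solution, the free boundary $\Gamma=S\cap\partial\Omega$ has locally finite $(n+1)$-dimensional measure (Corollary \ref{cor:cover}).
\item There are $\Lambda,\delta>0$ and a relatively closed, nowhere dense set $\Sigma\subset\Gamma$, of dimension at most $n+1-\delta$, such that $\Gamma\setminus\Sigma$ is a $C^\infty$ moving hypersurface and, in the classical sense,
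\begin{equation}\label{system}
\begin{cases}
u_t=\Delta u,\quad -v_t=\Delta v&\text{in }\Omega,\\
u=v=0,\quad |\nabla u|\,|\nabla v|=\Lambda&\text{on }\Gamma\setminus\Sigma
\end{cases}
\end{equation}
(Theorem \ref{thm:main}).
\item The set $\Sigma$ can be nonempty when $n=1$ (Theorem \ref{thm:sing}).
\end{enumerate}
We do not determine the optimal bound for the dimension of $\Sigma$.

\subsection{Structure of the paper}

In Section 2 we replace the volume constraint by the penalization of \cite{AAC} and construct an open maximizer. Section 3 gives the growth of the product of the two states, density estimates, and a bound for the size of the free boundary. In Section 4 we show that the maximizers have volume $m$ when the penalization parameter is small, which solves \eqref{problem}.

Section 5 studies blow-up limits and derives the free boundary condition in a weak form. In Section 6 we prove that flat free boundaries are smooth, and that the remaining points form a porous subset of $\Gamma$.

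\section{The Penalized Problem}

Write $z=(x,t)$, $x=(x',x_n)$ and $\|z\|=\max\{|x|,|t|^{1/2}\}$. The balls of this metric are the cylinders $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. We write $Q_r=Q_r(0)$ and $Q_r^+=Q_r\cap\{x_n>0\}$, and $N_\rho(A)$ is the open $\rho$-neighborhood of $A$. Gradients are spatial. Put $H=\partial_t-\Delta$ and $H^*=-\partial_t-\Delta$. The heat kernel $G$, extended by zero for $t\le0$, belongs to weak $L^{(n+2)/n}$. Hence
\begin{equation}\label{weakL}
\int_A G(z-z')\,dz\le C|A|^{2/(n+2)}
\end{equation}
for every point $z'$ and every measurable set $A$.

We identify a path with its graph, and we let $M$ be the finite measure $g(X_T)\,d\mathbb P$ on paths. For an open set $\Omega\subset S$, let $u(\cdot,t)$ be the density of $\mathbb P(X_t\in dx;\ (X_s,s)\in\Omega\text{ for }0<s\le t)$, and let
\[
v(x,t)=\mathbb E_{x,t}\big[g(X_T);\ (X_s,s)\in\Omega\text{ for }t\le s<T\big].
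\]
We use the standard properties of killed Brownian motion and its time reversal \cite{Doob}. Both functions are smooth in $\Omega$ and are zero at every point outside $\Omega$. They increase with $\Omega$, so they are bounded on compact subsets of $S$ independently of $\Omega$. In the sense of distributions in $S$,
\[
Hu=-\mu,\qquad H^*v=-\nu,
\]
where $\mu,\nu\ge0$ are carried by $S\setminus\Omega$. By It\^o's formula, $\mu$ is the distribution in $S$ of the point at which $(X_t,t)$ first leaves $\Omega$. The measure $\nu$ has the same meaning for the reversed motion started from $g\,dx$ at time $T$. The mean value inequality and a cutoff function give
\begin{equation}\label{mean}
\sup_{Q_r(z)}u\le \frac{C}{r^{n+2}}\int_{Q_{2r}(z)}u,\qquad
\mu(Q_r(z))\le \frac{C}{r^{2}}\int_{Q_{2r}(z)}u,
\end{equation}
and likewise for $v,\nu$. Objects belonging to sets $\Omega',\Omega'',\Omega_j$ carry the same primes or indices. We set
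\[
a(z,r)=\sup_{Q_r(z)}u,\qquad b(z,r)=\sup_{Q_r(z)}v .
\]

For $0<\eps<1$ let
\[
f_\eps(s)=\begin{cases}\eps(s-m)& s\le m,\\ (s-m)/\eps& s\ge m,\end{cases}
\qquad J_\eps(\Omega)=J(\Omega)-f_\eps(|\Omega|).
\]
We first maximize $J_\eps$ among all open subsets of $S$.

\begin{lem}\label{lem:identity}
Let $\Omega\subset\Omega'$ be open, with $\Omega'\setminus\Omega\Subset S$. Then
\begin{gather}
J(\Omega')-J(\Omega)=\int_{\Omega'\setminus\Omega}v'\,d\mu,\label{identity}\\
0\le u'-u\le\sup_{\Omega'\setminus\Omega}u',\qquad u'-u\le G*(\chi_{\Omega'\setminus\Omega}\,\mu)\quad\text{a.e.}\label{difference}
\end{gather}
The inequalities \eqref{difference} also hold for $v,\nu$, with time reversed.
\end{lem}

\begin{proof}
A path which stays in $\Omega'$ but not in $\Omega$ first leaves $\Omega$ at a point of $\Omega'\setminus\Omega$. The strong Markov property at this point gives \eqref{identity}. It also gives the last inequality, if we ignore all later killing. For the first upper bound in \eqref{difference}, stop the reversed motion when it first reaches $\Omega'\setminus\Omega$.
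\end{proof}

For $L\ge2$ let $\tau(L)\le Ce^{-cL^2}$ be the probability that Brownian motion reaches distance $L-1$ from its starting point within time $5$. We say that $\Omega$ is \emph{$L$-doubling} at $(z,r)$ if $Q_{2Lr}(z)\Subset S$ and
\[
\tau(L)\,a(z,2Lr)\le\tfrac14a(z,r),\qquad \tau(L)\,b(z,2Lr)\le\tfrac14b(z,r).
\]

\begin{lem}\label{lem:slice}
If $\Omega$ is $L$-doubling at $(z,r)$, where $z=(x,t)$, then for $r^2\le s\le4r^2$
\[
\sup_{B_{Lr}(x)}u(\cdot,t-s)\ge\tfrac12a(z,r),\qquad \sup_{B_{Lr}(x)}v(\cdot,t+s)\ge\tfrac12b(z,r).
\]
\end{lem}

\begin{proof}
Run the reversed motion from $z_1\in Q_r(z)$ until it reaches time $t-s$ or leaves $B_{Lr}(x)$. This gives
\[
u(z_1)\le\sup_{B_{Lr}(x)}u(\cdot,t-s)+\tau(L)a(z,2Lr).
\]
Now take the supremum over $z_1$. The proof for $v$ is the same.
\end{proof}

The next lemma gives existence, the upper growth bound and the exterior density estimate.

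\begin{lem}\label{lem:out}
Let the open sets $\Omega_j$ be $L$-doubling at $(z,r)$, with $a_j(z,r)\ge A>0$ and $b_j(z,r)\ge B>0$. Suppose that for every open $D\subset Q_{2Lr}(z)$
\[
J(\Omega_j\cup D)-J(\Omega_j)\le\Lambda_+|D\setminus\Omega_j|+o(1)\qquad\text{as }j\to\infty .
\]
Then either $|Q_r(z)\setminus\Omega_j|\to0$, or
\begin{equation}\label{alternative}
(AB/\Lambda_+)^{(n+2)/2}\le C(n,L)\limsup_{j\to\infty}|Q_{2Lr}(z)\setminus\Omega_j| .
\end{equation}
\end{lem}

\begin{proof}
By a parabolic change of scale, which replaces $\Lambda_+$ by $\Lambda_+r^2$, we may take $z=0$ and $r=1$. For $k\ge1$ set
\[
D_k=B_{L+1+1/k}\times(-2-\tfrac1k,\,2+\tfrac1k),\qquad y_k=\limsup_j|D_k\setminus\Omega_j|.
\]
Then $Q_1\subset D_k\subset Q_{2L}$. Fix $j,k$ and let $\Omega'=\Omega_j\cup D_k$. The function $u'\ge u_j$ is caloric in $D_k$. Apply Lemma \ref{lem:slice} to $u_j$ at the time halfway between the bottoms of $D_k$ and $D_{k+1}$. All the gaps between these two cylinders are at least $ck^{-2}$. Hence the parabolic Harnack inequality \cite{Moser}, chained over $O(k^4)$ steps, gives the first of the bounds
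\begin{equation}\label{harnack}
u'\ge Ae^{-Ck^4},\qquad v'\ge Be^{-Ck^4}\qquad\text{on }\overline D_{k+1},
\end{equation}
with $C=C(n,L)$. The second follows by reversing time.

Let $F=\overline D_{k+1}\setminus\Omega_j$ and $\Omega''=\Omega'\setminus F$, an open set containing $\Omega_j$. On $F$ we have $u''=0$. Integrating \eqref{difference} over $F$ and using \eqref{weakL}, we get
\[
Ae^{-Ck^4}|F|\le C\mu''(F)\,|F|^{2/(n+2)}.
\]
By \eqref{identity},
\[
J(\Omega')-J(\Omega_j)\ge J(\Omega')-J(\Omega'')\ge Be^{-Ck^4}\mu''(F).
\]
Let $j\to\infty$ and put $q=(n+2)/n$. We obtain
\[
y_{k+1}^{1/q}\le e^{Ck^4}\frac{\Lambda_+}{AB}\,y_k .
\]
If the first alternative fails, the numbers $y_k$ are bounded away from $0$. Taking logarithms and summing,
\[
q^{-k}\log y_{k+1}\le\log y_1+\sum_{i=1}^kq^{1-i}\Big(Ci^4-\log\frac{AB}{\Lambda_+}\Big).
\]
The left side tends to $0$, and $\sum_{i\ge1}q^{1-i}=(n+2)/2$. This is \eqref{alternative}.
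\end{proof}

\begin{thm}\label{thm:exist}
The functional $J_\eps$ has a saturated open maximizer.
\end{thm}

\begin{proof}
Let $\Omega_j$ be a maximizing sequence. It satisfies the comparison hypothesis of Lemma \ref{lem:out} with $\Lambda_+=1/\eps$. Pass to a subsequence such that $\sup_Qu_j$ and $\sup_Qv_j$ converge for every cylinder $Q\Subset S$ with rational center and radius. Taking infima over these cylinders, put
\[
U(z)=\inf_{Q\ni z}\lim_j\sup_Qu_j,\qquad V(z)=\inf_{Q\ni z}\lim_j\sup_Qv_j .
\]
Let $\Omega$ be the set of $z\in S$ such that $|Q_r(z)\setminus\Omega_j|\to0$ for some $r>0$. It is open. Since $|K\setminus\Omega_j|\to0$ for every compact $K\subset\Omega$, we have $|\Omega|\le\liminf|\Omega_j|$.

Suppose that $U(z)V(z)>0$. For each small $r$ and all large $j$ we have $a_j(z,r)\ge U(z)/2$ and $b_j(z,r)\ge V(z)/2$. The states are uniformly bounded near $z$. So there is $L$, independent of $r$, such that $\Omega_j$ is $L$-doubling at $(z,r)$ for small $r$ and large $j$. For small $r$ the inequality \eqref{alternative} is false. Hence $z\in\Omega$.

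Now let $K\subset S\setminus\Omega$ be compact and let $\sigma>0$. Since $UV=0$ on $K$, we can write $K=K_1\cup K_2$ with compact sets such that $v_j\le\sigma$ on $K_1$ and $u_j\le\sigma$ on $K_2$ for large $j$. Stopping at the first visit to $K_1$, we see that the paths which stay in $\Omega_j$ and meet $K_1$ have $M$-measure at most $\sigma u_0(\R^n)$. Reversing time, those which meet $K_2$ have measure at most
\[
\sigma\|g\|_\infty\int_{\R^n}\operatorname{Prob}\big(\text{the reversed motion from }(y,T)\text{ meets }K\big)\,dy\le C_K\sigma .
\]
Therefore $\limsup J(\Omega_j)\le J(S\setminus K)$. As $K$ increases to $S\setminus\Omega$, the right side decreases to $J(\Omega)$. Since $f_\eps$ is increasing, $\Omega$ is a maximizer, and so is its saturation.
\end{proof}

\section{Regularity of solutions to the penalized problem}

In this section $\Omega$ is a saturated maximizer of $J_\eps$ and $\Gamma=S\cap\partial\Omega$. Let $0<\Lambda_-\le\Lambda_+$ be such that
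\begin{equation}\label{optimal}
J(\Omega')-J(\Omega)\le\Lambda_+|\Omega'\setminus\Omega|,\qquad
J(\Omega)-J(\Omega'')\ge\Lambda_-|\Omega\setminus\Omega''|
\end{equation}
for all open $\Omega''\subset\Omega\subset\Omega'$ with $|\Omega'\setminus\Omega''|$ small enough. We can always take $\Lambda_-=\eps$ and $\Lambda_+=1/\eps$. If $|\Omega|\ne m$, we can take $\Lambda_-=\Lambda_+=f_\eps'(|\Omega|)$.

The constants $c,C$ in this section depend only on $n$ and $\Lambda_+/\Lambda_-$. ``Small $r$'' means $r\le r_K$ when the center lies in a compact set $K\subset S$. The radius $r_K$ may depend on $\Omega$.

\begin{lem}\label{lem:nondeg}
For $z\in S\cap\overline\Omega$ and small $r$ we have $a(z,r)b(z,r)\ge c\Lambda_-r^2$.
\end{lem}

\begin{proof}
Rescale to $z=0$, $r=1$, and write $a,b$ for $a(0,1),b(0,1)$. Put $D_k=Q_{1/2+2^{-k}}$, $y_k=|\Omega\cap D_k|$ and $\Omega''=\Omega\setminus\overline D_{k+1}$. Apply \eqref{mean} on cylinders of radius $c2^{-k}$. Since $u''\le u$, and $u,v$ vanish outside $\Omega$,
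\[
\sup_{\overline D_{k+1}}v\le C^kb\,y_k,\qquad \mu''(\overline D_{k+1})\le C^ka\,y_k .
\]
By \eqref{optimal} and \eqref{identity}, $\Lambda_-y_{k+1}\le C^{2k}ab\,y_k^2$. If $ab/\Lambda_-$ is small, this forces $y_k\to0$. That is impossible, because the open set $\Omega$ meets $Q_{1/2}$.
\end{proof}

It follows that $u,v>0$ in $\Omega$. Indeed, by the strong maximum principle a zero of either function in $\Omega$ would make it vanish on a cylinder contained in $\Omega$.

\begin{thm}\label{thm:growth}
For $z\in\Gamma$ and small $r$,
\begin{gather}
c\Lambda_-r^2\le a(z,r)\,b(z,r)\le C\Lambda_+r^2,\label{product}\\
c\le\frac{|Q_r(z)\setminus\Omega|}{|Q_r|}\le1-c,\label{density}\\
c\le\frac{\mu(Q_r(z))}{r^na(z,r)}\le C,\qquad c\le\frac{\nu(Q_r(z))}{r^nb(z,r)}\le C.\label{measures}
\end{gather}
Moreover, if $R\ge1$ and $Rr$ is small, then
\begin{equation}\label{doubling}
a(z,Rr)\le CR^2a(z,r),\qquad b(z,Rr)\le CR^2b(z,r).
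\end{equation}
In particular $\Omega$ is $L$-doubling at $(z,r)$ for some $L=L(n,\Lambda_+/\Lambda_-)$.
\end{thm}

\begin{proof}
Put $\Phi(r)=a(z,r)b(z,r)/(\Lambda_+r^2)$, and fix $L_0\ge2$ with $8L_0^2\tau(L_0)\le1/4$. Suppose $\Phi(2L_0r)\le2\Phi(r)$. Since $a$ and $b$ are positive and nondecreasing in $r$, each grows by a factor at most $8L_0^2$ from $r$ to $2L_0r$. So $\Omega$ is $L_0$-doubling at $(z,r)$. Apply Lemma \ref{lem:out} to the constant sequence $\Omega$. The first alternative is excluded because $\Omega$ is saturated, and the second gives $\Phi(r)\le C(n)$. In all cases, therefore,
\[
\Phi(r)\le\max\{C(n),\tfrac12\Phi(2L_0r)\}.
\]
Iterate this up to a fixed scale, at which $\Phi$ is bounded locally uniformly in $z$. We get $\Phi(r)\le C(n)$ for small $r$. With Lemma \ref{lem:nondeg} this proves \eqref{product}. Then \eqref{doubling} follows from the monotonicity of $a$ and $b$, and the last assertion from the decay of $\tau$.

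Lemma \ref{lem:out} at scale $r/(2L)$ and \eqref{product} give the lower bound in \eqref{density}. The upper bound follows from \eqref{doubling} and from
\[
a(z,r/2)\le Cr^{-n-2}a(z,r)\,|\Omega\cap Q_r(z)|,
\]
which is a consequence of \eqref{mean}.

The upper bounds in \eqref{measures} come from \eqref{mean} and \eqref{doubling}. For the lower bound let $\Omega'=\Omega\cup Q_{2Lr}(z)$. By \eqref{harnack} with $k=1$, we have $u'\ge c\,a(z,r)$ on $Q_r(z)$. Integrate \eqref{difference} over $Q_r(z)\setminus\Omega$, and use \eqref{density} and \eqref{weakL}:
\[
c\,a(z,r)\,r^{n+2}\le Cr^2\mu(Q_{2Lr}(z)).
\]
By \eqref{doubling} this is the required bound. The proof for $\nu$ is the same.
\end{proof}

Thus $\mu$ and $\nu$ are doubling measures on $\Gamma$. We have no bound of order $r^{n+1}$ for either of them, but their geometric mean has this order, which suffices to control the size of $\Gamma$.

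\begin{cor}\label{cor:cover}
For every compact $A\subset\Gamma$ and small $\rho$,
\begin{equation}\label{cover}
|N_\rho(A)|\le C\Lambda_-^{-1/2}\rho\,\big(\mu(N_\rho(A))\,\nu(N_\rho(A))\big)^{1/2}.
\end{equation}
In particular, $\Gamma$ has locally finite parabolic Hausdorff measure of dimension $n+1$.
\end{cor}

\begin{proof}
Let $z_1,\dots,z_N$ be a maximal $2\rho$-separated subset of $A$. The cylinders $Q_\rho(z_i)$ are disjoint, and the cylinders $Q_{3\rho}(z_i)$ cover $N_\rho(A)$. By \eqref{product}, \eqref{measures} and the Cauchy--Schwarz inequality,
\begin{align*}
cN\Lambda_-^{1/2}\rho^{n+1}&\le\sum_i\big(\mu(Q_\rho(z_i))\,\nu(Q_\rho(z_i))\big)^{1/2}\\
&\le\big(\mu(N_\rho(A))\,\nu(N_\rho(A))\big)^{1/2}.\qedhere
\end{align*}
\end{proof}

\section{The Original Problem}

We now show that $|\Omega|=m$ when $\eps$ is small. As before, $\Omega$ is a saturated maximizer of $J_\eps$. In this section the constants do not depend on $\eps$ or $\Omega$.

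Fix a tube $\Omega_0$ of volume $m$ around a segment which joins the support of $u_0$ at time $0$ to the essential support of $g$ at time $T$. Then $J(\Omega_0)>0$, and
\[
J(\Omega)\ge J(\Omega_0)+f_\eps(|\Omega|).
\]
For small $\eps$ this gives $|\Omega|\le m+1$ and $J(\Omega)\ge J(\Omega_0)/2$. Let $\mathcal A$ be the set of paths which stay in $\Omega$, and let $\mathcal A_R$ consist of those which also satisfy $\sup_t|X_t|<R$. Since $M$ is finite, there are $R,c_0>0$ with
\begin{equation}\label{mass}
M(\mathcal A_R)\ge c_0 .
\end{equation}
For $t\in I=[T/3,2T/3]$ and every Borel set $B\subset\R^n$ we have
\begin{equation}\label{marginal}
M(X_t\in B)\le C|B|.
\end{equation}
Finally, suppose $|\Omega|\ne m$ and put $\lambda=f_\eps'(|\Omega|)$. By \eqref{mean}, the masses of $\mu$ and $\nu$ on compact sets are bounded in terms of the data. So \eqref{cover} gives, for every compact $K\subset S$,
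\begin{equation}\label{layer}
|N_\rho(\Gamma\cap K)|\le C_K\lambda^{-1/2}\rho\qquad\text{for all sufficiently small }\rho .
\end{equation}

The first lemma bounds the multiplier by comparing the total flux with the area of the free boundary. For this step in the stationary case see \cite{AAC} and \cite[Lemma 4.1]{FSS}.

\begin{lem}
For small $\eps$ we have $|\Omega|\le m$.
\end{lem}

\begin{proof}
By \eqref{mass} and \eqref{marginal}, $|\Omega\cap(B_R\times I)|\ge c$. Hence the lines parallel to $e_1$ which meet this set have $n$-dimensional measure at least some $c_1>0$. Fix $R'\ge R$ with $(m+1)/(2R')\le c_1/2$. The lines whose segment $|x_1|\le R'$ lies in $\Omega$ have measure at most $c_1/2$. Each of the other lines meets $\Gamma\cap K$, where $K=[-R',R']^n\times I$. Thus $|N_\rho(\Gamma\cap K)|\ge c_1\rho$. If $|\Omega|>m$, then \eqref{layer} gives $c_1\le C\eps^{1/2}$, which is false for small $\eps$.
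\end{proof}

\begin{lem}
For small $\eps$ we have $|\Omega|\ge m$.
\end{lem}

\begin{proof}
Let $h(t)=\eta(t)e_1$, where $\eta\in C_c^\infty(0,T)$, $0\le\eta\le1$ and $\eta=1$ on $I$. Averaging \eqref{marginal} over $I$ gives
\[
M(X\in\mathcal A_R,\ X+\sigma h\in\mathcal A)\le C\big|\Omega\cap\big((B_R+\sigma e_1)\times I\big)\big| .
\]
For $\sigma=2R,4R,\dots$ the sets on the right are disjoint. So there is $\sigma\in[2R,\sigma_0]$, with $\sigma_0$ independent of $\eps$, such that
\[
\mathcal B=\{X\in\mathcal A_R:\ X+\sigma h\notin\mathcal A\}\quad\text{satisfies}\quad M(\mathcal B)\ge c_0/2 .
\]
Let $s=\sigma/N$ with $N$ large, and put
\[
\mathcal D=\{X\notin\mathcal A:\ X-sh\in\mathcal A,\ \sup_t|X_t|\le R+\sigma_0\}.
\]
For each $X\in\mathcal B$ there is $k\in\{1,\dots,N\}$ with $X+ksh\in\mathcal D$. Translation by $ksh$ changes neither $X_0$ nor $X_T$. Its Cameron--Martin density is bounded on bounded sets of paths, because $\int h'\cdot dX=-\int h''\cdot X\,dt$. Hence
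\[
c_0/2\le\sum_{k=1}^NM(\mathcal D-ksh)\le CN\,M(\mathcal D),
\]
so that $M(\mathcal D)\ge cs$.

Let $K=\overline B_{R+\sigma_0+1}\times\operatorname{spt}\eta$. If a point of a path in $\mathcal D$ lies outside $\Omega$, a spatial segment of length at most $s$ in $K$ joins it to $\Omega$. So the paths in $\mathcal D$ stay in $\Omega'=\Omega\cup N_{2s}(\Gamma\cap K)$. If $|\Omega|<m$, then for large $N$ we get from \eqref{optimal} and \eqref{layer}
\[
cs\le J(\Omega')-J(\Omega)\le\eps\,|N_{2s}(\Gamma\cap K)|\le C\eps^{1/2}s .
\]
This is false for small $\eps$.
\end{proof}

\begin{thm}\label{thm:original}
Problem \eqref{problem} has a solution. For small $\eps$, its solutions are exactly the maximizers of $J_\eps$.
\end{thm}

\begin{proof}
Maximizers of $J_\eps$ exist by Theorem \ref{thm:exist}. By the two lemmas, applied to their saturations, they have volume $m$. On sets of volume $m$ we have $J_\eps=J$.
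\end{proof}

\section{Blow-ups and the free boundary condition}

From now on $\Omega$ is a saturated solution of \eqref{problem}, and $\eps$ is fixed as in Theorem \ref{thm:original}. A \emph{rescaling} at $z_0=(x_0,t_0)\in\Gamma$ is a pair
\[
\frac{u(x_0+rx,t_0+r^2t)}{\kappa r},\qquad \frac{\kappa\,v(x_0+rx,t_0+r^2t)}{r},
\]
together with the corresponding image of $\Omega$. Here $\kappa>0$, and we allow rotations in space. The estimates of Section 3 are invariant under rescaling.

Consider rescalings $(\Omega_j,u_j,v_j)$ for which $a_j(0,1)$ is bounded above and away from zero, and for which these estimates hold on cylinders exhausting $\R^{n+1}$. By \eqref{product} and \eqref{doubling}, $u_j,v_j\le C(1+\|z\|)^2$. Pass to a subsequence such that every rational cylinder eventually lies in $\Omega_j$, or eventually misses $\overline\Omega_j$, or eventually meets $\Gamma_j$. Let $\Omega_\infty$ and $Z_\infty$ be the unions of the cylinders of the first and second kinds. The remaining set $\Gamma_\infty$ is the local Hausdorff limit of $\Gamma_j$, and it is a null set by \eqref{cover}.

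For a further subsequence, $u_j,v_j$ converge smoothly in $\Omega_\infty$. We extend the limits by zero. The convergence then holds in $L^1_{\rm loc}(\R^{n+1})$, and $\mu_j,\nu_j$ converge weakly. We call the result a \emph{limit}. We will use the following facts about limits.

\begin{itemize}
\item Lemma \ref{lem:nondeg} and \eqref{product}--\eqref{doubling} hold at all scales, with new constants. To pass the suprema to the limit, use \eqref{mean}. In particular $u_\infty,v_\infty>0$ in $\Omega_\infty$, and $\Gamma_\infty=\partial\Omega_\infty=\partial Z_\infty$.
\item By Lemma \ref{lem:slice}, for $(x,t)\in\Gamma_\infty$, all $r>0$ and both signs,
\begin{equation}\label{notime}
\overline B_{Lr}(x)\times\{t\pm r^2\}\not\subset Z_\infty .
\end{equation}
\item A blow-up of a limit at a point of $\Gamma_\infty$ is again a limit, by a diagonal argument.
\item If the limit is $(\alpha x_n^+,\beta x_n^+)$, then by \eqref{mean} the convergence is locally uniform. Also, every compact subset of $\{x_n<0\}$ eventually misses $\Omega_j$.
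\end{itemize}

The next lemma adapts the classical argument for the asymptotic development at one-sided points \cite{CS}. Notice that at first it gives information on $u$ only in the past, and on $v$ only in the future.

\begin{lem}\label{lem:asym}
Let $(u,v)$ be a limit with the origin on its free boundary. In each of the following cases $a(0,r)$ and $b(0,r)$ are comparable to $r$ as $r\to0$. Let $(U,V)$ be any blow-up at the origin with $\kappa=1$.
\begin{enumerate}
\item If $u=v=0$ in $\{x_n<0\}$, then $(U,V)=(\alpha^*x_n^+,\beta^*x_n^+)$ for some $\alpha^*,\beta^*>0$.
\item If $u\ge\alpha x_n^+$ and $v\ge\beta x_n^+$ a.e., with $\alpha,\beta>0$, then the measure $-HU$ is at least $\alpha\,dx'dt$ on $\{x_n=0,\ t<0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Hopf's lemma in the following form. If $K\subset Q_R^+\cap\{t<0\}$ is compact, there are $\rho,c>0$ such that every $w\ge0$ with $Hw\ge0$ in $Q_R^+$ satisfies
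\begin{equation}\label{hopf}
w\ge c\,x_n\int_Kw\qquad\text{a.e. in }Q_\rho^+ .
\end{equation}
Write $u_r(x,t)=u(rx,r^2t)/r$.

(1) Comparison with caloric functions in $Q_1^+$ gives $u,v\le Cx_n^+$ near $0$. With \eqref{product} this proves the assertion on $a,b$. Let $\alpha(r)=\sup_{Q_r^+}u/x_n$, which decreases to some $\alpha^*>0$ as $r\to0$. Apply \eqref{hopf} to $w=\alpha(Rr)x_n-u_r$. We get
\[
c\int_Kw\le\alpha(Rr)-\alpha(\rho r)\to0 .
\]
So $U\le\alpha^*x_n^+$, with equality a.e.\ for $t<0$. In the same way $V\le\beta^*x_n^+$, with equality a.e.\ for $t>0$. Hence $U+V>0$ a.e.\ in $\{x_n>0\}$. By \eqref{density}, this half-space contains no free boundary point. Thus $HU=H^*V=0$ there, and uniqueness for the heat equation in a half-space gives equality at all times.

(2) The assertion on $a,b$ again follows from \eqref{product}. By \eqref{density}, $u$ is caloric in $\{x_n>0\}$. Now $\alpha(r)=\inf_{Q_r^+}u/x_n$ increases to some $\alpha^*\in[\alpha,\infty)$ as $r\to0$. Applying \eqref{hopf} to $u_r-\alpha(Rr)x_n$, we get $U=\alpha^*x_n$ in $\{x_n>0,\ t<0\}$.

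Consequently every $z\in\{x_n=0,\ t<0\}$ is a free boundary point of $(U,V)$. At these points $b(z,r)\ge\beta r$, so \eqref{product} gives $U\le C|x_n|$ for $t<0$. The function $U^-=U\chi_{\{x_n<0\}}$ is then subcaloric for $t<0$, as the limit of the subcaloric functions $(U^--s)^+$ when $s\downarrow0$. Since $U=\alpha^*x_n^++U^-$ there, the claim follows.
\end{proof}

We call $\lambda$ a \emph{lower slope} at $z_0\in\Gamma$ if $\lambda=\alpha\beta$, with $\alpha,\beta>0$, and for some unit vector $e$
\begin{align*}
u(z)&\ge\alpha\big((x-x_0)\cdot e\big)^+-o(\|z-z_0\|),\\
v(z)&\ge\beta\big((x-x_0)\cdot e\big)^+-o(\|z-z_0\|).
\end{align*}
\emph{Upper slopes} are defined by the opposite inequalities. To obtain one multiplier for the whole free boundary, we add volume near one point and remove the same volume near another, as in \cite{AAC} and \cite[Lemma 5.1]{FSS}.

\begin{lem}\label{lem:slopes}
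There is $\Lambda\in[\eps,1/\eps]$ such that all lower slopes are at most $\Lambda$ and all upper slopes are at least $\Lambda$.
\end{lem}

\begin{proof}
Let $\lambda_1=\alpha\beta$ be a lower slope at $z_1$, and let $\lambda_2$ be an upper slope at $z_2$. It suffices to prove
\begin{equation}\label{three}
\lambda_1\le1/\eps,\qquad\lambda_2\ge\eps,\qquad\lambda_1\le\lambda_2 .
\end{equation}
The last inequality is clear if $z_1=z_2$.

Blow up twice at both points, with $\kappa=1$, rotating so that $e=e_n$ at each. By Lemma \ref{lem:asym} and a diagonal argument, there is one sequence $r_j\to0$ with two properties. At $z_1$, the limit of the rescaled measures $\mu_j$ is at least $\alpha\,dx'dt$ on $\{x_n=0,\ t<0\}$. At $z_2$, the rescalings converge to $(\alpha^*x_n^+,\beta^*x_n^+)$, where $\alpha^*\beta^*\le\lambda_2$. We work in the rescaled variables. Volumes and increments of $J$ are both divided by $r_j^{n+2}$.

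Let $D=\{(x',t):|x'|<1,\ -2<t<-1\}$. Fix $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$ and $\ell=\int\eta>0$. Let $s>0$ be small.

\emph{Adding volume near $z_1$.} Put $d=x_n+s\eta$ and $P=\{0<d<1,\ (x',t)\in D\}$, and let $\Omega'=\Omega_j\cup P$. Then $|P\setminus\Omega_j|\le s\ell+o(1)$. With $A=1+\|H^*\eta\|_\infty$, the function
\[
\psi=\beta\big(d-As\,d(2-d)\big)
\]
satisfies $H^*\psi\le0$ in $P$, and $\psi\le\beta x_n^+\le v_j+o(1)$ on $\partial P$. Stopping the motion at its exit from $P$, we get $v'\ge\psi-o(1)$ in $P$. By \eqref{identity}, the gain in $J$ is at least
\begin{equation}\label{gain}
\int_P\psi\,d\mu_j-o(1)\ge(1-2As)\lambda_1s\ell-o(1).
\end{equation}

\emph{Removing volume near $z_2$.} Put $K=\{-1\le x_n\le s\eta,\ (x',t)\in\overline D\}$ and $\Omega''=\Omega_j\setminus K$. Then $|K\cap\Omega_j|=s\ell+o(1)$. On $K$ we have $u_j\le\alpha^*s+o(1)$ and $v_j\le\beta^*s\eta+o(1)$. By \eqref{difference}, $u''=\alpha^*x_n^++O(s)+o(1)$ on bounded sets. Let $\zeta=\eta(x',t)\chi(x_n)$, where $\chi\ge0$ is a cutoff equal to $1$ on $[-1,1]$. Then
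\[
\int\zeta\,d\mu''=-\int u''H^*\zeta=\alpha^*\ell+O(s)+o(1).
\]
Also, $\mu''(K)$ is bounded by \eqref{mean}. So the loss in $J$ is
\begin{equation}\label{loss}
\int_Kv_j\,d\mu''\le\beta^*s\int\zeta\,d\mu''+o(1)\le\lambda_2s\ell+O(s^2)+o(1).
\end{equation}
Insert \eqref{gain} and \eqref{loss} in \eqref{optimal}, and let $j\to\infty$ and then $s\to0$. This gives the first two inequalities of \eqref{three}. Each of them uses only one of the two points.

If $z_1\ne z_2$, first add $P$ and then remove $K$. In the original variables, $\mu$ and $\nu$ give mass $O(r_j^{n+1})$ to the added set, by \eqref{measures}. By \eqref{difference}, the addition changes $u$ and $v$ near $z_2$ by $O(r_j^{n+1})=o(r_j)$. So \eqref{loss} remains valid after the addition. The final volume is at most $m+o(r_j^{n+2})$. Since $\Omega$ maximizes $J_\eps$, we get $(1-2As)\lambda_1s\ell\le\lambda_2s\ell+O(s^2)$. Let $s\to0$.
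\end{proof}

Dividing $g$ by $\Lambda$, we assume from now on that $\Lambda=1$. By a \emph{solution} in a cylinder we mean a triple $(\Omega,u,v)$ with the following properties. The functions $u,v$ are bounded, positive in the open set $\Omega$, and zero outside it. They satisfy $Hu\le0$ and $H^*v\le0$ in the cylinder, and they are smooth with $Hu=H^*v=0$ in $\Omega$. There is no lower slope greater than $1$ and no upper slope less than $1$. Rescalings of our optimal triple are solutions.

We write $\bar u,\bar v$ for the upper semicontinuous envelopes, and $\partial Q$ for the full topological boundary of a cylinder.

\begin{lem}\label{lem:compare}
Let $(\Omega,u,v)$ be a solution near a closed cylinder $\overline Q$. Let $\varphi,\psi$ be smooth near $\{z+se_n:z\in\overline Q,\ |s|\le s_0\}$, with $\partial_n\varphi,\partial_n\psi>0$ and with the same zero set. Write $\varphi_s=\varphi(\cdot+se_n)$ and $\psi_s=\psi(\cdot+se_n)$.
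\begin{enumerate}
\item Suppose $H\varphi<0$, $H^*\psi<0$, and $|\nabla\varphi||\nabla\psi|>1$ on the zero set. If the inequalities $\varphi_s\le u$, $\psi_s\le v$ hold on $\overline Q$ for $s=-s_0$ and on $\partial Q$ for $s=0$, then they hold on $\overline Q$ for $s=0$.
\item Suppose $H\varphi>0$, $H^*\psi>0$, and $|\nabla\varphi||\nabla\psi|<1$ on the zero set. If the inequalities $\bar u\le\varphi_s$, $\bar v\le\psi_s$ hold on $\overline\Omega\cap\overline Q$ for $s=s_0$ and on $\overline\Omega\cap\partial Q$ for $s=0$, then they hold on $\overline\Omega\cap\overline Q$ for $s=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take the largest $s\le0$ for which the inequalities hold on $\overline Q$, and suppose $s<0$. Since $u,v$ are lower semicontinuous, one of them is an equality at some point $z$, and $z\notin\partial Q$. The differential inequalities exclude $z\in\Omega$. So $\varphi_s(z)=\psi_s(z)=0$ and $z\in\partial\Omega$. Then $|\nabla\varphi_s(z)||\nabla\psi_s(z)|>1$ is a lower slope, a contradiction.

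(2) Take the smallest admissible $s\ge0$, and suppose $s>0$. There is a contact point $z\in\overline\Omega\cap Q$, say $\bar u(z)=\varphi_s(z)$. If this value is positive, then $u-\varphi_s\le0$ and $H(u-\varphi_s)\le-c<0$ in a full neighborhood of $z$. By the maximum principle $u-\varphi_s\le-c'<0$ near $z$, which is impossible. If the value is zero, then $z\in\partial\Omega$ and we have an upper slope less than $1$.
\end{proof}

\begin{cor}\label{cor:plane}
If a limit has the form $(\alpha x_n^+,\beta x_n^+)$, then $\alpha\beta=1$.
\end{cor}

\begin{proof}
Let $\omega=1-2|x|^2-2t^2$, so that $\omega\le-1$ on $\partial Q_1$. If $\alpha\beta>1$, choose $\alpha'<\alpha$ and $\beta'<\beta$ with $\alpha'\beta'>1$, and put
\[
d=x_n+\sigma\omega,\qquad\varphi=\alpha'(d+kd^2),\qquad\psi=\beta'(d+kd^2).
\]
Choose $k>0$ small, and then $\sigma>0$ small. For large $j$, Lemma \ref{lem:compare}(1) applies to $(u_j,v_j)$ in $Q_1$, with $s_0=2$. It gives $u_j(0)\ge\varphi(0)>0$, although $0\in\Gamma_j$.

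If $\alpha\beta<1$, take $\alpha'>\alpha$ and $\beta'>\beta$ with $\alpha'\beta'<1$, and change the signs of $k$ and $\sigma$. Part (2) gives $\bar u_j(0)\le\varphi(0)<0$, again a contradiction.
\end{proof}

\section{Regularity of the free boundary}

A point of $\Gamma$ is \emph{regular} if near it, after a rotation in space, $\Omega=\{x_n>\gamma(x',t)\}$ with $\gamma\in C^\infty$, the states are $C^\infty$ up to $\Gamma$, and \eqref{system} holds. Let $\Sigma$ be the set of the other points of $\Gamma$. It is relatively closed. A solution in $Q_1$ is \emph{$\theta$-flat} if
\[
(x_n-\theta)^+\le u,\,v\le(x_n+\theta)^+\qquad\text{in }Q_1 .
\]
We prove that flatness implies regularity by De Silva's method \cite{DS}, which was adapted to the elliptic product condition in \cite{MTV}. In our case the linearized problem is
\begin{equation}\label{linear}
\begin{cases}
Hp=\operatorname{div}F,\quad H^*q=\operatorname{div}\tilde F&\text{in }Q_1^+,\\
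p=q,\quad\partial_np+\partial_nq=k&\text{on }Q_1\cap\{x_n=0\},
\end{cases}
\end{equation}
with $F=\tilde F=0$ and $k=0$.

We glue a pair $(p,q)$ into one function $w$, equal to $p$ for $x_n\ge0$ and to $q(x',-x_n,t)$ for $x_n\le0$. A \emph{test function} is obtained in this way from smooth $p_0,q_0$ which agree on $\{x_n=0\}$. Its \emph{jump} is $\partial_np_0+\partial_nq_0$. In the viscosity sense, the condition $\partial_np+\partial_nq=0$ means that a test function touching $w$ from above at a point of the plane has nonnegative jump there, and one touching from below has nonpositive jump. As we will see, $w$ then solves
\begin{equation}\label{gevrey}
\operatorname{sgn}(x_n)\,w_t=\Delta w .
\end{equation}
Equations which change their direction of time in this way are classical; see \cite{BG}. We prove the estimates that we need. Below, $C^\alpha$ and $C^{1+\alpha}$ are the parabolic H\"older spaces, with $0<\alpha<1$.

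\begin{lem}\label{lem:linear}
\leavevmode
\begin{enumerate}
\item A bounded continuous viscosity solution of the homogeneous problem \eqref{linear} is smooth up to $\{x_n=0\}$. Each derivative is bounded in $Q_{1/2}^+$ by $C\|(p,q)\|_\infty$.
\item A $C^{1+\alpha}$ solution of \eqref{linear} satisfies
\[
\|(p,q)\|_{C^{1+\alpha}(Q_{1/2}^+)}\le C\big(\|(p,q)\|_\infty+\|(F,\tilde F,k)\|_{C^\alpha}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\varsigma=\operatorname{sgn}x_n$. We first prove \eqref{gevrey} in the sense of distributions. Let $\tilde w$ be a sup-convolution of $w$ in the variables $(x',t)$; see \cite{CIL}. In a smaller cylinder it is a viscosity subsolution, and it is Lipschitz in $t$ with some constant $C_1$.

Suppose a smooth function $\phi(x)$ touches $\tilde w(\cdot,t_0)$ strictly from above at $x_0$. As $\sigma\downarrow0$, the function
\[
\tilde w+\sigma|x_n|-\phi-(t-t_0)^2/\sigma
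\]
has local maxima tending to $(x_0,t_0)$. The jump condition keeps them off the plane, so the equation gives $\Delta\phi(x_0)\ge-C_1$. Hence $\Delta\tilde w\ge-C_1$ in distributions. It follows that $\Delta\tilde w-\varsigma\tilde w_t$ is a measure whose negative part is absolutely continuous. It is nonnegative off the plane, so it is nonnegative. Remove the regularization, and repeat the argument with $-w$. This gives \eqref{gevrey}.

Now mollify $w$ in $(x',t)$. By the equation, $\partial_n^2w$ is then locally bounded. Testing with $\zeta^2w$, where $\zeta$ is a cutoff, bounds $\|\zeta\nabla w\|_2$ by $C\|w\|_2$. So $W=\zeta^2w$ satisfies $\Delta W-\varsigma W_t=h$, with $\|h\|_2\le C\|w\|_2$. Take the Fourier transform in $(x',t)$:
\[
\hat W''-(|\xi|^2+i\tau\varsigma)\hat W=\hat h .
\]
In the next three displays the norms are in $L^2(dx_n)$. Put $Y=|\tau|\,\|\hat W\|$. Multiplying by the conjugate of $\hat W$ and taking real parts, and then using the equation, we get
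\[
\|\hat W'\|^2+|\xi|^2\|\hat W\|^2\le\|\hat h\|\,\|\hat W\|,\qquad\|\hat W''\|\le2\|\hat h\|+Y .
\]
Multiplying instead by the conjugate of $\varsigma\hat W$ and taking imaginary parts,
\[
|\tau|\,\|\hat W\|^2\le\|\hat h\|\,\|\hat W\|+2|\hat W(0)|\,|\hat W'(0)| .
\]
Since $|f(0)|^2\le\|f\|\,\|f'\|$ for $f\in H^1(\R)$, it follows that
\[
Y\le\|\hat h\|+2\|\hat h\|^{1/2}\big(2\|\hat h\|+Y\big)^{1/2}.
\]
Hence $Y\le C\|\hat h\|$. By Plancherel's theorem, the $L^2$ norms of $\nabla w$ and $w_t$ on any smaller cylinder are bounded by $C\|w\|_2$. Derivatives in $(x',t)$ solve the same equation, so we can iterate. The equation controls the remaining derivatives on each side, and Sobolev's embedding finishes the proof.

(2) Multiply $F,\tilde F$ by a cutoff equal to $1$ on $Q_{3/4}$. Solve the two equations in the half-space with zero boundary values, the first forward and the second backward in time. These solutions satisfy the classical $C^{1+\alpha}$ estimate \cite{Lieberman}. After subtracting them and using another cutoff, we may assume that in $Q_{3/4}$ we have $F=\tilde F=0$, and that $k\in C^\alpha$ has compact support.

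The forward and backward Poisson extensions of a function $\zeta(x',t)$ have normal derivatives with symbols $-\sqrt{|\xi|^2+i\tau}$ and $-\sqrt{|\xi|^2-i\tau}$. Define $\zeta$ by
\[
\hat\zeta=-\frac{\hat k}{2\operatorname{Re}\sqrt{|\xi|^2+i\tau}} .
\]
This multiplier is locally integrable, smooth away from the origin, and parabolically homogeneous of degree $-1$. By the Littlewood--Paley characterization of H\"older spaces, $\|\zeta\|_{C^{1+\alpha}}\le C\|k\|_{C^\alpha}$. The two Poisson extensions of $\zeta$ obey the same bound, and their normal derivatives add up to $k$. Subtract them and apply (1).
\end{proof}

Consider now $\theta_j$-flat solutions with $\theta_j\to0$, and put
\[
\tilde u_j=(u_j-x_n)/\theta_j,\qquad\tilde v_j=(v_j-x_n)/\theta_j .
\]
For a subsequence these converge locally uniformly in $Q_1^+$ to functions $p,q$ with $Hp=H^*q=0$. On $Q_1\cap\{x_n\ge0\}$ define the half-relaxed limits
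\[
p_*(z)=\liminf_{j\to\infty,\ z'\to z}\tilde u_j(z'),\qquad
p^*(z)=\limsup_{j\to\infty,\ \Omega_j\ni z'\to z}\tilde u_j(z'),
\]
and likewise $q_*,q^*$. They take values in $[-1,1]$. Off the plane, let $w_*=w^*$ be the function glued from $(p,q)$. On the plane, let $w_*=\min\{p_*,q_*\}$ and $w^*=\max\{p^*,q^*\}$.

\begin{lem}\label{lem:linearize}
A test function touching $w_*$ from below at a point of $\{x_n=0\}$ has nonpositive jump there. One touching $w^*$ from above has nonnegative jump.
\end{lem}

\begin{proof}
Suppose $(p_0,q_0)$ touches $w_*$ from below at $z_0$ with positive jump. Add $-|z-z_0|^2-sx_n+Ax_n^2$ to both functions, with $s>0$ small and $A$ large, where $|\cdot|$ is the Euclidean norm. Then, near a small closed cylinder $\overline Q$ centered at $z_0$,
\[
Hp_0<0,\qquad H^*q_0<0,\qquad\partial_np_0+\partial_nq_0>0 .
\]
Moreover, for some $\sigma>0$ we have $p_*\ge p_0+2\sigma$ and $q_*\ge q_0+2\sigma$ on $\partial Q\cap\{x_n\ge0\}$. Put $d_j=x_n+\theta_j(p_0(x',0,t)+\sigma)$ and
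\[
\varphi_j=x_n+\theta_j\big(p_0(x',d_j,t)+\sigma\big),\qquad
\psi_j=x_n+\theta_j\big(q_0(x',d_j,t)+\sigma\big).
\]
For large $j$ both functions increase in $x_n$ and vanish exactly where $d_j=0$. Also
\begin{gather*}
H\varphi_j=\theta_jHp_0+O(\theta_j^2),\qquad H^*\psi_j=\theta_jH^*q_0+O(\theta_j^2),\\
|\nabla\varphi_j|\,|\nabla\psi_j|=1+\theta_j(\partial_np_0+\partial_nq_0)+O(\theta_j^2).
\end{gather*}
In $\{x_n<0\}$ the functions $\tilde u_j,\tilde v_j$ tend to $+\infty$. So by compactness $\varphi_j\le u_j$ and $\psi_j\le v_j$ on $\partial Q$ for large $j$. By flatness, Lemma \ref{lem:compare}(1) applies with $s_0=C\theta_j$. It gives $w_*(z_0)\ge p_0(z_0)+\sigma$, a contradiction.

For $w^*$, reverse the signs of the added terms and of $\sigma$, and use part (2) of that lemma.
\end{proof}

We say that a solution is \emph{trapped in $[s_-,s_+]$} on a set if $(x_n+s_-)^+\le u,v\le(x_n+s_+)^+$ there.

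\begin{lem}\label{lem:osc}
There are $\theta_0,\rho_0\in(0,1/2)$, depending only on $n$, with the following property. Suppose a solution with $0\in\Gamma$ is trapped on $Q_1$ in an interval of length $\theta\le\theta_0$. Then it is trapped on $Q_{\rho_0}$ in an interval of length $(1-\rho_0)\theta$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples for $\rho_0=1/j$, with lengths $\theta_j\to0$. Write the intervals as $\theta_j[s_j,s_j+1]$. They contain $0$, so the solutions are $\theta_j$-flat, and we may assume $s_j\to s$. Then $s\le w_*\le w^*\le s+1$.

Suppose $p(e_n/2,-1/2)\ge s+1/2$. By Hopf's lemma, $p\ge s+cx_n$ near the origin for some $c>0$. If $w_*(0)=s$, the pair $(s+cx_n,s)$ touches $w_*$ from below with positive jump, contrary to Lemma \ref{lem:linearize}. So $w_*(0)>s$. Hence for some $\sigma>0$ and all large $j$, the solutions are trapped on $Q_\sigma$ in $\theta_j[s_j+\sigma,s_j+1]$. This is a contradiction.

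If $p(e_n/2,-1/2)\le s+1/2$, argue in the same way with $w^*$.
\end{proof}

\begin{lem}\label{lem:improve}
There are $\theta_1,C>0$ and $\rho\in(0,1/4)$, depending only on $n$, with the following property. If a solution is $\theta$-flat, $\theta\le\theta_1$ and $0\in\Gamma$, then
\[
(x\cdot e-\rho\theta/2)^+\le u/\kappa,\ \kappa v\le(x\cdot e+\rho\theta/2)^+\qquad\text{in }Q_\rho
\]
for some $\kappa>0$ and some unit vector $e$ with $|\kappa-1|+|e-e_n|\le C\theta$.
\end{lem}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence with $\theta_j\to0$, with $\rho,C$ depending only on $n$. Each point of $Q_{1/2}\cap\{x_n=0\}$ is a limit of points $z_j\in\Gamma_j$. For fixed $i$ and large $j$ we can apply Lemma \ref{lem:osc} $i$ times, starting from $Q_{1/2}(z_j)$. So $w^*-w_*\le2(1-\rho_0)^i$ at that point, for every $i$.

Thus $w=w_*=w^*$ is continuous in $Q_{1/2}$, and $w(0)=0$ because $0\in\Gamma_j$. By Lemmas \ref{lem:linearize} and \ref{lem:linear} there is $\xi\in\R^n$, with $|\xi|\le C$, such that
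\[
|p-\xi'\cdot x'-\xi_nx_n|+|q-\xi'\cdot x'+\xi_nx_n|\le C\rho^2\qquad\text{in }\overline{Q_\rho^+}.
\]
Fix $\rho$ with $C\rho^2\le\rho/4$. Take $\kappa=1+\theta_j\xi_n$, and let $e$ be the unit vector in the direction of $(\theta_j\xi',1)$. By the definition of the half-relaxed limits, both $u_j/\kappa$ and $\kappa v_j$ are at least $x\cdot e-\theta_j(\rho/4+o(1))$ in $Q_\rho$. They are at most $x\cdot e+\theta_j(\rho/4+o(1))$ in $\Omega_j\cap Q_\rho$. This gives the conclusion for large $j$.
\end{proof}

\begin{thm}\label{thm:flat}
There is $\theta_2=\theta_2(n)>0$ such that, for a $\theta_2$-flat solution, every point of $\Gamma\cap Q_{1/2}$ is regular.
\end{thm}

\begin{proof}
Iterate Lemma \ref{lem:improve} at each $z_0\in\Gamma\cap Q_{3/4}$, and define $\alpha$ by $\rho^\alpha=1/2$. We obtain $\kappa(z_0)$ and $e(z_0)$, within $C\theta_2$ of $1$ and $e_n$, such that $u/\kappa(z_0)$ and $\kappa(z_0)v$ lie between the two functions
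\[
\big((x-x_0)\cdot e(z_0)\pm C\theta_2\|z-z_0\|^{1+\alpha}\big)^+ .
\]
Hence in $Q_{2/3}$ the set $\Omega$ is the region above a $C^{1+\alpha}$ graph $x_n=\gamma(x',t)$. Combining these expansions with interior estimates, we see that $u-x_n$ and $v-x_n$ have $C^{1+\alpha}$ norm at most $C\theta_2$ up to the graph. Also $|\nabla u||\nabla v|=1$ on the graph.

For higher regularity we use one hodograph transform for each state. Near a point of the graph, define $P$ and $R$ for $y\ge0$ by
\[
u(x',P(x',y,t),t)=y,\qquad v(x',R(x',y,t),t)=y .
\]
They are $C^{1+\alpha}$ up to $\{y=0\}$, and their gradients are $C\theta_2$-close to $e_n$ in $C^\alpha$. With $\mathbf A(\xi)=\big(\xi',-(1+|\xi'|^2)/\xi_n\big)$ they satisfy
\[
\begin{cases}
P_t=\operatorname{div}\mathbf A(\nabla P),\quad -R_t=\operatorname{div}\mathbf A(\nabla R)&\text{for }y>0,\\
P=R,\quad P_yR_y=1+|\nabla_{x'}P|^2&\text{for }y=0 .
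\end{cases}
\]
Note that $D\mathbf A(e_n)$ is the identity. Let $(p,q)$ be the increment of $(P,R)$ under a translation in $(x',t)$. It solves \eqref{linear}, with $F,\tilde F,k$ linear in $(\nabla p,\nabla q)$ and with coefficients of $C^\alpha$ norm at most $C\theta_2$. For small $\theta_2$ these terms can be absorbed: apply Lemma \ref{lem:linear}(2) and the interior estimate at all scales, and use the covering lemma of \cite{Simon}. So the estimate of Lemma \ref{lem:linear}(2) holds for this perturbed linear system as well.

Applying it to difference quotients in $x'$ gives $\nabla_{x'}P,\nabla_{x'}R\in C^{1+\alpha}$. Increments of step $h$ in $t$ are $O(|h|^{(1+\alpha)/2})$. So the estimate shows that second differences in $t$ are $O(|h|^{1+\alpha})$. Hence $P,R$ are Lipschitz in $t$; see \cite[Lemma 5.6]{CC}. Applying the estimate to difference quotients in $t$ now gives $P_t,R_t\in C^{1+\alpha}$.

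Suppose that all derivatives in $(x',t)$ of order at most $i$ belong to $C^{1+\alpha}$. Those of order $i$ solve the linearized system, and its coefficients and data have first derivatives in $(x',t)$ of class $C^\alpha$. The same argument therefore gives order $i+1$. Thus $\gamma=P(\cdot,0,\cdot)$ is $C^\infty$. Boundary regularity for the heat equation then shows that $u$ and $v$ are smooth up to $\Gamma$.
\end{proof}

We have no monotonicity formula with which to classify blow-ups. We show instead that every limit has at least one flat point. This makes $\Sigma$ porous in $\Gamma$. Porosity is used in a similar way to bound the singular set for the Mumford--Shah functional in \cite{Rigot}.

\begin{lem}\label{lem:onepoint}
Every limit has a free boundary point at which some blow-up is $(x_n^+,x_n^+)$.
\end{lem}

\begin{proof}
Choose a cylinder $Q_\sigma(x_0,t_0)\subset Z_\infty$ and a number $N>L^2/\sigma$. Consider the ellipsoids
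\[
\mathcal E_s=\{|x-x_0|^2+N^2(t-t_0)^2<s^2\}.
\]
Then $\mathcal E_\sigma\subset Z_\infty$. Take the largest $s\ge\sigma$ with $\mathcal E_s\subset Z_\infty$, and a point $z^*\in\partial\mathcal E_s\cap\Gamma_\infty$.

The point $z^*$ is not one of the poles $(x_0,t_0\pm s/N)$. Indeed, for $r^2=s/N$ we have $\overline B_{Lr}(x_0)\times\{t_0\}\subset\mathcal E_s$, which at a pole would contradict \eqref{notime}. So the normal to $\mathcal E_s$ at $z^*$ has a nonzero spatial part, and the parabolic blow-ups of $\mathcal E_s$ at $z^*$ converge, after a rotation, to $\{x_n<0\}$.

Any blow-up of the limit at $z^*$ therefore vanishes in this half-space. Blow up once more. By Lemma \ref{lem:asym}(1) and Corollary \ref{cor:plane} we obtain $(\alpha x_n^+,\alpha^{-1}x_n^+)$ for some $\alpha>0$. A diagonal sequence and a change of $\kappa$ give the claim.
\end{proof}

\begin{thm}\label{thm:main}
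Let $\Omega$ be a saturated solution of \eqref{problem}. The regular points form a relatively open dense subset of $\Gamma$. There is $\delta>0$ such that, for every compact $K\subset S$ and all small $\rho$,
\[
|N_\rho(\Sigma\cap K)|\le C_K\rho^{1+\delta}.
\]
In particular, the parabolic Hausdorff dimension of $\Sigma$ is at most $n+1-\delta$.
\end{thm}

\begin{proof}
We claim that there is $c>0$ such that, for $z\in\Gamma$ and small $r$,
\begin{equation}\label{porous}
Q_{cr}(z')\subset Q_r(z)\setminus\Sigma\qquad\text{for some }z'\in\Gamma .
\end{equation}
If not, take a counterexample for each $c=j^{-2}$, in a cylinder where the estimates of Section 3 hold at all scales. Rescale this cylinder to $Q_j$, choosing $\kappa$ so that $a_j(0,1)=1$. Then every cylinder of radius $1/j$ which is centered on $\Gamma_j$ and contained in $Q_j$ contains a singular point.

Pass to a limit, and let $z^*$ and $\rho_i\to0$ be the point and the blow-up radii of Lemma \ref{lem:onepoint}. Choose $j_i\to\infty$ fast enough, with $j_i\rho_i\to\infty$, and points $z_i\in\Gamma_{j_i}$ with $\|z_i-z^*\|=o(\rho_i)$. The rescalings of $(u_{j_i},v_{j_i})$ at $z_i$, with radius $\rho_i$ and suitable $\kappa$, then converge to $(x_n^+,x_n^+)$. For large $i$ they are $\theta_2$-flat. By Theorem \ref{thm:flat}, the cylinder $Q_{\rho_i/2}(z_i)$ contains no singular point. This contradiction proves \eqref{porous}, and with it the density of the regular points.

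Write $N_r=N_r(\Sigma\cap K)$, and let $\{z_i\}$ be a maximal $2r$-separated subset of $\Sigma\cap K$. Let $z_i'$ be given by \eqref{porous}. The cylinders $Q_{cr/2}(z_i')$ are disjoint and lie in $N_r\setminus N_{cr/2}$, while the cylinders $Q_{4r}(z_i')$ cover $N_r$. Since $\mu$ is doubling on $\Gamma$,
\[
\mu(N_r)\le C\sum_i\mu(Q_{cr/2}(z_i'))\le C\big(\mu(N_r)-\mu(N_{cr/2})\big).
\]
Iterating, we get $\mu(N_\rho)\le C_K\rho^{2\delta}$, with $\delta>0$ independent of $K$. Since $\nu$ is locally finite, \eqref{cover} gives the stated bound. It implies that $\Sigma\cap K$ is covered by $C_K\rho^{-(n+1-\delta)}$ cylinders of radius $2\rho$.
\end{proof}

\begin{rem*}
By Fubini's theorem and Fatou's lemma, for a.e.\ $t$ the slice of $\Sigma$ at time $t$ has Hausdorff dimension at most $n-1-\delta$. If $n=1$, it is empty for a.e.\ $t$.
\end{rem*}

Finally, the singular set cannot be omitted from Theorem \ref{thm:main}, because an optimal region may have to split.

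\begin{thm}\label{thm:sing}
Let $n=1$, let $u_0$ be the unit mass at $0$, and let $g$ be the indicator function of $\{N\le|x|\le N+1\}$. For suitable $m$ and $N$, every saturated solution of \eqref{problem} has $\Sigma\ne\emptyset$.
\end{thm}

\begin{proof}
Normalize $M$ to be a probability measure. Under $M$, the process $X_t-tX_T/T$ is a Brownian bridge independent of $X_T$. Choose $W$ so that its modulus stays below $W-1$ with probability at least $0.9$. Let $m=4WT$ and $N>6W$.

The two tubes $\{|x\mp Nt/T|<W\}$ have total area at most $m$. The paths which stay in a given tube have measure at least $0.45$, and no path stays in both. So for an optimal $\Omega$, the paths which stay in $\Omega$ have measure at least $0.9$. Each tube therefore contains a set of such paths of positive measure.

Two independent Brownian paths from $0$ almost surely meet at arbitrarily small positive times. Hence we can choose paths $\omega^+$ and $\omega^-$ in $\Omega$, one in each tube, which do so. We have
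\[
\int_0^T(\omega^+-\omega^-)\,dt\ge(N-2W)T>m .
\]
So there is a point $(x_2,t_2)\in S\setminus\Omega$ with $\omega^-(t_2)<x_2<\omega^+(t_2)$. Let $t_1>0$ be the last time before $t_2$ at which the two paths meet. The set
\[
\{(x,t):\ t_1\le t\le t_2,\ \omega^-(t)\le x\le\omega^+(t)\}\setminus\Omega
\]
is compact and nonempty. Let $z^*$ be a point of it with the least time coordinate. Then $z^*$ lies strictly between the two paths, at a time later than $t_1$. All points near $z^*$ at earlier times belong to $\Omega$. So $z^*\in\Gamma$, and $\Omega$ is not one side of a graph $x=\gamma(t)$ near $z^*$. Hence $z^*\in\Sigma$.
\end{proof}

\end{document}
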